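\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Isom}{\mathrm{Isom}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title[Surface groups and complete flat manifolds]{Surface groups and complete flat manifolds of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the signatures in which a complete flat pseudo-Riemannian manifold can have the fundamental group of a closed surface of genus at least two. Such a manifold of signature $(p,q)$ exists if and only if $\min(p,q)\geq 2$ and $p+q\geq 6$. The case of signature $(2,1)$ is a theorem of Mess. In all the excluded signatures, which include Lorentzian signature in every dimension, we show that a finitely generated fundamental group is virtually an extension of a free group by a virtually solvable group. For the existence, we show that any two distinct marked hyperbolic structures on a closed surface form the linear part of a proper affine action on $\R^{2,1}\oplus\R^{2,1}$.
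\end{abstract}
\maketitle

\section{Introduction}

Let $\R^{p,q}$ denote $\R^{p+q}$ with a quadratic form of signature $(p,q)$. A connected, geodesically complete, flat pseudo-Riemannian manifold of signature $(p,q)$ is a quotient $\Gamma\backslash\R^{p,q}$, where $\Gamma$ is a subgroup of
$$\Isom(\R^{p,q})=\OO(p,q)\ltimes\R^{p+q}$$
acting freely and properly discontinuously. We abbreviate ``properly discontinuous'' to {\it proper}. By a {\it surface group} we mean the fundamental group of a closed orientable surface $\Sigma_g$ of genus $g\geq 2$.

In Riemannian signature, $\Gamma$ is virtually abelian by Bieberbach's theorem. Milnor \cite{Mi77} asked whether a group with a proper affine action must be virtually polycyclic, and Margulis \cite{Ma83} answered in the negative with proper actions of free groups on $\R^{2,1}$. By the work of Fried and Goldman \cite{FG83}, surface groups were essentially the only other candidates in dimension $3$. They were ruled out by Mess \cite{Me07}, and other proofs were given by Goldman and Margulis \cite{GM00} and by Labourie \cite{La01}. This leads to the following question.

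\begin{ques}\label{ques}
In which signatures does Mess's theorem hold?
\end{ques}

The obstructions in higher dimensions that we know of assume something about the quotient or about the linear part. Goldman and Kamishima \cite{GK84} proved that a {\it compact} complete flat Lorentzian manifold has a virtually polycyclic fundamental group. Abels, Margulis and Soifer \cite{AMS02} excluded linear parts which are {\it Zariski dense} in $\SO(p,q)$, for $p\geq q+2\geq 3$ and for $p=q+1$ with $q$ even. Danciger and Zhang \cite{DZ19} excluded {\it Hitchin} linear parts. In the other direction, Danciger, Gu\'eritaud and Kassel \cite{DGK20} constructed the first proper affine actions of surface groups. Their smallest examples act on $\mathfrak{so}(3,1)$, which has signature $(3,3)$. Further examples on this and other complex simple Lie algebras are due to Bridgeman, Canary and Sambarino \cite{BCS26}.

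We answer Question \ref{ques} completely.

\begin{thm}\label{thm:main}
Let $g\geq 2$. There is a complete flat pseudo-Riemannian manifold of signature $(p,q)$ with fundamental group $\pi_1(\Sigma_g)$ if and only if
$$\min(p,q)\geq 2\quad\text{and}\quad p+q\geq 6.$$
\end{thm}

\subsection*{The Margulis invariant}
An isometry $\gamma$ of $\R^{2,1}$ with loxodromic linear part in $\SO_0(2,1)$ translates along a canonically oriented spacelike line. The signed translation length $\alpha(\gamma)$ is its {\it Margulis invariant}. Margulis showed that $\alpha$ has constant sign on a group acting properly. Goldman and Margulis \cite{GM00} identified $\alpha(\gamma)$ with the derivative of the length of $\gamma$ under a deformation of the underlying hyperbolic structure. No infinitesimal deformation of a closed surface lengthens every closed geodesic, and this explains Mess's theorem.

On a sum of two copies of $\R^{2,1}$ there are two invariants $\alpha_0$ and $\alpha_1$. Each of them must still change sign, unless it vanishes identically. We will see that their sum can nevertheless be uniformly positive.

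\subsection*{Statement of the main results}
The obstruction in Theorem \ref{thm:main} is a special case of a structure theorem, which makes no assumption on the linear part or on the quotient.

\begin{thm}\label{thm:structure}
Suppose that $\min(p,q)\leq 1$ or $p+q\leq 5$. Let $\Gamma$ be a finitely generated subgroup of $\Isom(\R^{p,q})$ acting properly. Then a finite index subgroup of $\Gamma$ maps onto a free group, possibly trivial, with virtually solvable kernel.
\end{thm}

The product of one of Margulis's manifolds with a flat torus shows that both the kernel and the quotient can be infinite. By Stallings's theorem that finitely generated torsion-free virtually free groups are free, we obtain:

\begin{cor}
If the fundamental group of a complete flat Lorentzian manifold, of any dimension, is Gromov hyperbolic, then it is free.
\end{cor}

A representation $\pi_1(\Sigma_g)\to\SO_0(2,1)$ is {\it Fuchsian} if it is discrete and faithful. Equivalently \cite{Go88}, its Euler number is $\pm(2g-2)$, the extreme value in the Milnor--Wood inequality.

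\begin{thm}\label{thm:pairs}
Let $j_0,j_1:\pi_1(\Sigma_g)\to\SO_0(2,1)$ be Fuchsian representations which are not conjugate in $\OO(2,1)$. Then $j_0\oplus j_1$ is the linear part of a proper affine action on $\R^{2,1}\oplus\R^{2,1}$.
\end{thm}

These actions preserve the sum and the difference of the two quadratic forms, which have signatures $(4,2)$ and $(3,3)$.

\subsection*{Outline of the proof of Theorem \ref{thm:main}}
For the existence, we join $j_0$ to $j_1$ by a Weil--Petersson geodesic and use its two outward tangent vectors as translation parts. If $\ell_\gamma(t)$ is the length of $\gamma$ along the geodesic, then
$$\alpha_0(\gamma)+\alpha_1(\gamma)=\ell_\gamma'(1)-\ell_\gamma'(0),$$
which is uniformly positive by the convexity of length functions.

For the obstruction, the main case is that of a group preserving an orthogonal splitting $\R^{k,1}\oplus W'$ with $\Isom(W')$ amenable. The action on $\R^{k,1}$ alone need not be proper, so both summands have to be controlled together. We follow a null line of $\R^{k,1}$ and choose group elements one after another. Each element stretches the line, steers it back towards the origin, and keeps the accumulated isometry of $W'$ bounded. An infinite sequence of such choices contradicts properness. For $k\geq 3$ we can steer because a holonomy group acts irreducibly. For $k=2$ we can steer as soon as $\alpha$ takes both signs.

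In signature $(3,2)$ two other cases arise. In the first, the group contains an element which contracts an isotropic plane, and a determinant computation contradicts properness. In the second, an element of infinite order has a fixed point.

\subsection*{Structure of the paper}
Section \ref{sec:background} fixes notation and states the results that we quote. Theorem \ref{thm:pairs} is proved in Section \ref{sec:pairs}. Section \ref{sec:lorentz} treats actions with a Lorentzian summand, and Section \ref{sec:32} reduces signature $(3,2)$ to that case. Theorems \ref{thm:structure} and \ref{thm:main} are deduced in Section \ref{sec:proofs}.

\section{Background}\label{sec:background}

We write $L(\gamma)$ for the linear part of an affine map $\gamma$. Affine maps act on vectors and on linear subspaces through their linear parts. A group $\Gamma$ fails to act properly exactly when there are pairwise distinct $\gamma_n\in\Gamma$ and points $x_n$ such that both $(x_n)$ and $(\gamma_nx_n)$ are bounded.

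\subsection{Discrete and Zariski dense subgroups}\label{sub:discrete}
A discrete subgroup of an amenable Lie group is amenable. If it is also linear, it is virtually solvable by the Tits alternative \cite{Ti72}.

We will use the following theorem of Auslander \cite[Theorem 8.24]{Ra72}. Let $\Gamma$ be a discrete subgroup of a Lie group $G$, and let $R$ be a closed connected solvable normal subgroup. Then the closure of the image of $\Gamma$ in $G/R$ has a solvable identity component.

In a Zariski dense subgroup of a connected semisimple real algebraic group, the $\R$-regular elements are Zariski dense (Benoist--Labourie and Prasad, see \cite[Theorem 6.36]{BQ16}). When the group is split, such elements lie in maximal split tori, so they have real eigenvalues in every algebraic representation.

A subgroup of $\SO_0(k,1)$, not necessarily discrete, is {\it nonelementary} if it has no finite orbit in $\HH^k\cup\partial\HH^k$. Its limit set $\Lambda$ is then infinite, and the pairs $(\gamma^+,\gamma^-)$ of attracting and repelling points of its loxodromic elements are dense in $\Lambda\times\Lambda$ (see \cite[Chapter 7]{DSU17}). Since no orbit is finite, every loxodromic element has a conjugate in the group with which it shares no fixed point. An elementary subgroup has amenable closure.

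\subsection{Null lines in Minkowski space}\label{sub:null}
Let $k\geq 2$, and fix an auxiliary Euclidean norm $\|\cdot\|$ on $\R^{k,1}$. We identify $\partial\HH^k$ with the set of isotropic lines through the origin. For $\xi\in\partial\HH^k$, the Lorentzian form induces a Euclidean norm $|\cdot|$ on
$$N_\xi=\xi^\perp/\xi.$$
For $\xi\neq\eta$, the space $\xi^\perp\cap\eta^\perp$ projects isometrically onto both $N_\xi$ and $N_\eta$. This defines an isometry
$$h_{\xi\eta}:N_\eta\longrightarrow N_\xi.$$
For an isometry $\sigma$ and a nonzero $v\in\xi$, put $\lambda(\sigma,\xi)=\|L(\sigma)v\|/\|v\|$.

A {\it null hyperplane} is an affine hyperplane $H$ parallel to $\xi^\perp$ for some $\xi=\xi(H)$. The affine lines of direction $\xi$ in $H$ form a Euclidean affine space $H/\xi$ modelled on $N_\xi$. Every affine line $D$ of isotropic direction lies in a unique null hyperplane $H(D)$. Let $o(H)\in H/\xi$ be the line through the point of $H$ of least norm, and put
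$$u(D)=D-o(H(D)),\qquad d(\sigma,H)=\sigma^{-1}o(\sigma H)-o(H).$$
Both are vectors of $N_\xi$, and both depend continuously on their arguments. Since $\sigma$ maps $H/\xi$ isometrically onto $\sigma H/\sigma\xi$, we have
\begin{align}
|u(\sigma D)|&=|u(D)-d(\sigma,H(D))|,\label{eq:position}\\
d(\tau\sigma,H)&=d(\sigma,H)+\sigma^{-1}d(\tau,\sigma H).\label{eq:cocycle}
\end{align}

We compute in coordinates $(x_+,x_0,x_-)\in\R\times\R^{k-1}\times\R$ in which the form is $|x_0|^2-2x_+x_-$. Let $\infty$ be the line spanned by $(0,0,1)$, so that $N_\infty=\R^{k-1}$. The other points of $\partial\HH^k$ are identified with the points $a\in\R^{k-1}$, through the vectors $v_a=(1,a,|a|^2/2)$. The vector $h_{a\infty}(z)$ is the class of $(0,z,\langle a,z\rangle)$.

\begin{lem}\label{lem:reflection}
For $a\neq b$, the map $h_{\infty b}h_{ba}h_{a\infty}$ is the orthogonal reflection $r_{a-b}$ of $\R^{k-1}$ in the hyperplane $(a-b)^\perp$.
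\end{lem}

\begin{proof}
We have $\langle v_a,v_b\rangle=-|a-b|^2/2$. Hence $(0,z,\langle a,z\rangle)+sv_a$ is orthogonal to $v_b$ for $s=-2\langle z,a-b\rangle/|a-b|^2$. Subtracting $sv_b$ gives a vector with $x_+=0$ and $x_0=z+s(a-b)$.
\end{proof}

For $\lambda>0$, $m\in\OO(k-1)$ and $t\in\R^{k-1}$, let
$$T_{\lambda,m,t}(x_+,x_0,x_-)=(\lambda x_+,\ mx_0+t,\ \lambda^{-1}x_-).$$

\begin{lem}\label{lem:model}
Let $T_n=T_{\lambda_n,m_n,t_n}$, where $\lambda_n\to\infty$ and $|t_n|/\lambda_n\to0$. Then, uniformly on compact sets of null hyperplanes $H$ with $\xi=\xi(H)\neq\infty$,
$$T_nH\to\{x_-=0\},\qquad\lambda(T_n,\xi)\to\infty,\qquad d(T_n,H)=-h_{\xi\infty}(m_n^{-1}t_n)+O(1).$$
\end{lem}

\begin{proof}
The linear part of $T_n$ sends $v_a$ to $\lambda_nv_{m_na/\lambda_n}$. Thus $T_n$ sends the hyperplane $\langle x,v_a\rangle=c$ to
$$\langle x,v_{m_na/\lambda_n}\rangle=(c+\langle m_na,t_n\rangle)/\lambda_n.$$
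This gives the two limits. Parametrize $H/\xi$ by the coordinate $x_0$ of the point where a line meets $\{x_+=0\}$, and do the same for $T_nH$. In these parameters $T_n$ is the map $z\mapsto m_nz+t_n$, while $o(H)$ and $o(T_nH)$ stay bounded.
\end{proof}

Call an affine isometry $\gamma$ {\it loxodromic} if its linear part is a loxodromic element of $\SO_0(k,1)$. It is then conjugate to some $T_{\lambda,m,t}$ with $\lambda>1$, so Lemma \ref{lem:model} applies to its powers. In particular there is a null hyperplane $H_\gamma$, with $\xi(H_\gamma)=\gamma^+$, such that $\gamma^nH\to H_\gamma$ locally uniformly on $\{\xi(H)\neq\gamma^-\}$.

\subsection{The Margulis invariant and length functions}\label{sub:margulis}
Let $k=2$. The lines $N_\xi$ carry an $\SO_0(2,1)$-invariant orientation, which we fix. We may then regard $d$ as a real valued additive cocycle. The sign of $h_{\xi\eta}$ does not depend on the pair $(\xi,\eta)$, and it is $-1$ by Lemma \ref{lem:reflection}.

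For a loxodromic $\gamma$, let $\nu(\gamma)$ be the unit vector orthogonal to $\gamma^+$ and $\gamma^-$ which is positive in $N_{\gamma^+}$. The Margulis invariant is
\begin{equation}\label{eq:alpha}
\alpha(\gamma)=\langle\gamma x-x,\nu(\gamma)\rangle,
\end{equation}
for any point $x$. It is invariant under conjugation in $\SO_0(2,1)\ltimes\R^{2,1}$. Moreover $\alpha(\gamma^{-1})=\alpha(\gamma)$, because $\nu(\gamma^{-1})=-\nu(\gamma)$. Lemma \ref{lem:model} gives
\begin{equation}\label{eq:drift}
d(\gamma^n,H)=-n\alpha(\gamma)+O(1)\qquad(n\to+\infty),
\end{equation}
locally uniformly on $\{\xi(H)\neq\gamma^-\}$.

Let $j$ be a Fuchsian representation of $\pi=\pi_1(\Sigma_g)$. An affine action with linear part $j$ is given by a cocycle $c$. We write $\alpha_c$ for its Margulis invariant, which is linear in $c$. Since $\R^{2,1}$ is the adjoint representation, $H^1(\pi,\R^{2,1})$ is the tangent space to Teichm\"uller space at $j$. Let $\ell_\gamma$ be the geodesic length function of $\gamma\neq 1$. We quote three results.

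\begin{thm}[Goldman--Margulis \cite{GM00}]\label{thm:GM}
With a suitable scaling of this identification, $\alpha_c(\gamma)=d\ell_\gamma([c])$ for all $\gamma\neq1$.
\end{thm}

\begin{thm}[Thurston {\cite[Theorem 5.1]{Th86}}]\label{thm:thurston}
At every point of Teichm\"uller space, the differentials of the logarithms of the lengths of nonzero measured laminations form the boundary of a convex neighborhood of the origin in the cotangent space.
\end{thm}

Weighted simple closed curves are dense among measured laminations, and these differentials vary continuously. Hence the two theorems show that {\it $\alpha_c$ takes both signs unless $c$ is a coboundary}.

\begin{thm}[Wolpert \cite{Wo87}, Wolf {\cite[Theorem 1.1]{Wo12}}]\label{thm:wolf}
Any two points of Teichm\"uller space are joined by a Weil--Petersson geodesic. Along such a geodesic,
$$\ell_\gamma''(t)\ \geq\ \int_{\gamma_t}2\,(2-\Delta_t)^{-1}\big(\|\Phi_t\|^2\big)\,ds.$$
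Here $\Phi_t$ is the holomorphic quadratic differential representing the velocity. The pointwise norm, the (nonpositive) Laplacian $\Delta_t$ and the closed geodesic $\gamma_t$ are those of the hyperbolic metric at time $t$.
\end{thm}

\section{Proper actions from pairs of hyperbolic structures}\label{sec:pairs}

The last step of the following proof is the easy direction of the properness criterion of Goldman, Labourie and Margulis \cite{GLM09}, adapted to two summands.

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
After conjugating each of them in $\OO(2,1)$, we may regard $j_0$ and $j_1$ as distinct points of Teichm\"uller space. Join them by a Weil--Petersson geodesic parametrized by $[0,1]$. As $\Phi_t\neq0$, the integrand in Theorem \ref{thm:wolf} is everywhere positive, by the strong maximum principle. It is continuous on the compact space $[0,1]\times\Sigma_g$. The metrics along the segment are uniformly bi-Lipschitz, so there is $\varepsilon>0$ such that
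$$\ell_\gamma''(t)\geq\varepsilon\,\ell_\gamma(0)\qquad\text{for all }\gamma\neq1\text{ and }t\in[0,1].$$

Let $c_0$ be a cocycle for $j_0$ representing minus the velocity at $t=0$. Let $c_1$ be a cocycle for $j_1$ representing the velocity at $t=1$. The pair $(c_0,c_1)$ defines an affine action on $\R^{2,1}\oplus\R^{2,1}$. By Theorem \ref{thm:GM},
\begin{equation}\label{eq:positive}
\alpha_{c_0}(\gamma)+\alpha_{c_1}(\gamma)=\ell_\gamma'(1)-\ell_\gamma'(0)\geq\varepsilon\,\ell_\gamma(0).
\end{equation}

Suppose that the action is not proper, and take distinct $\gamma_n$ with $(x_n)$ and $(\gamma_nx_n)$ bounded. After passing to a subsequence, $\gamma_n$ and $\gamma_n^{-1}$ converge to points $\omega^+$ and $\omega^-$ of the Gromov boundary of $\pi$. Multiplying all $\gamma_n$ on the left by a fixed element, we may assume that $\omega^+\neq\omega^-$.

For $i=0,1$, the axes of $j_i(\gamma_n)$ then converge to a geodesic of $\HH^2$. Hence the vectors $\nu(j_i(\gamma_n))$ are bounded, and by \eqref{eq:alpha} so are the numbers $\alpha_{c_i}(\gamma_n)$. On the other hand, $\ell_{\gamma_n}(0)\to\infty$, since the axes of the $j_0(\gamma_n)$ meet a fixed compact set and $j_0$ is discrete and faithful. This contradicts \eqref{eq:positive}.
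\end{proof}

\section{Actions with a Lorentzian summand}\label{sec:lorentz}

This section is devoted to the following proposition.

\begin{prop}\label{prop:lorentz}
Let $k\geq2$, and let a group $\Gamma$ act isometrically on $\R^{k,1}$. Assume that its linear part is a nonelementary subgroup of $\SO_0(k,1)$ whose limit set $\Lambda$ spans $\R^{k,1}$. If $k=2$, assume also that $\alpha$ takes both signs. Let $\varphi:\Gamma\to A$ be a homomorphism to an amenable Lie group.

Then there are pairwise distinct $\gamma_n\in\Gamma$ and points $x_n\in\R^{k,1}$ such that $(x_n)$, $(\gamma_nx_n)$ and $(\varphi(\gamma_n))$ are all bounded.
\end{prop}

Here a sequence in $A$ is {\it bounded} if it is relatively compact. Throughout the section we keep these hypotheses and assume, for a contradiction, that the conclusion fails.

\subsection{Sequences which move null lines in a fixed direction}

\begin{defn}
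A sequence $(\delta_n)$ in $\Gamma$ is {\it directed} if $(\varphi(\delta_n))$ is bounded and the following holds. There are a point $\eta\in\partial\HH^k$, a unit vector $e\in N_\eta$, a null hyperplane $H^+$ and numbers $R_n\to+\infty$ such that
$$\delta_nH\to H^+,\qquad\lambda(\delta_n,\xi)\to\infty,\qquad R_n^{-1}d(\delta_n,H)\to h_{\xi\eta}(e),$$
uniformly on compact sets of null hyperplanes $H$ with $\xi=\xi(H)\neq\eta$.
\end{defn}

\begin{lem}\label{lem:directed}
Directed sequences exist. If $k=2$, they exist with either sign of $e$.
\end{lem}

\begin{proof}
Choose two conjugate loxodromic elements $\beta_1,\beta_2\in\Gamma$ with four distinct fixed points. If $k=2$, we can prescribe the sign of their common Margulis invariant. Put $B=\{\beta_1^{\pm1},\beta_2^{\pm1}\}$, and choose a null hyperplane $H_0$ whose direction $\xi_0$ is none of the four points. Take compact neighborhoods $U_\beta$ of $H_\beta$, for $\beta\in B$, and $U_0$ of $H_0$, whose images in $\partial\HH^k$ are pairwise disjoint.

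By Lemma \ref{lem:model}, we can fix $N$ so large that
$$\beta^NH\in U_\beta\quad\text{and}\quad\lambda(\beta^N,\xi(H))\geq2$$
for all $\beta\in B$ and all $H$ in one of the five sets other than $U_{\beta^{-1}}$. If $k=2$, then by \eqref{eq:drift} we can also arrange that, for these $H$, the number $d(\beta^N,H)$ has absolute value at least $1$ and the sign of $-\alpha(\beta_1)$.

Let $\delta$ be a reduced word of length $r\geq1$ in $\beta_1^{\pm N},\beta_2^{\pm N}$. Then $\delta H_0$ and $\delta^{-1}H_0$ lie in $\bigcup_{\beta\in B}U_\beta$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:words}
\lambda(\delta,\xi_0)\geq2^r,\qquad|d(\delta,H_0)|\leq Cr,
\end{equation}
with $C$ independent of $\delta$. In particular $\beta_1^N$ and $\beta_2^N$ generate a free group. This group cannot embed discretely in the amenable group $A$. So there are reduced words $\delta_n$, of lengths $r_n\to\infty$, with $(\varphi(\delta_n))$ bounded.

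The element $\delta_n$ sends the pair $(H_0,\delta_n^{-1}H_0)$ to the pair $(\delta_nH_0,H_0)$. Both pairs stay in a compact subset of the space of pairs of nonparallel null hyperplanes. The group $\Isom(\R^{k,1})$ acts transitively on this space. The stabilizer of $(\{x_-=0\},\{x_+=0\})$ consists of the maps $\pm T_{\lambda,m,t}$. Hence
$$\delta_n=f_n\,T_{\lambda_n,1,t_n}\,f_n',$$
where $(f_n)$ and $(f_n')$ are bounded in $\Isom(\R^{k,1})$. By \eqref{eq:words}, the ratio $\lambda_n/2^{r_n}$ is bounded away from $0$ and $|t_n|=O(r_n)$.

If $(t_n)$ had a bounded subsequence, the corresponding $\delta_n$ and the points $(f_n')^{-1}(0)$ would satisfy the conclusion of Proposition \ref{prop:lorentz}. Thus $R_n=|t_n|$ tends to infinity. Pass to a subsequence along which $f_n$, $f_n'$ and $t_n/R_n$ converge. By Lemma \ref{lem:model} and \eqref{eq:cocycle}, the sequence $(\delta_n)$ is then directed, with $\eta=\lim\xi(\delta_n^{-1}H_0)\neq\xi_0$.

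If $k=2$, then $d(\delta_n,H_0)$ has the sign of $-\alpha(\beta_1)$, and therefore so does $h_{\xi_0\eta}(e)$. Hence both signs of $e$ occur.
\end{proof}

\subsection{Every direction can be corrected}
Let $Y$ be the compact space of pairs $(\xi,w)$, where $\xi\in\partial\HH^k$ and $w\in N_\xi$ is a unit vector. For $k\geq3$, the next lemma is a weak form of the known density of holonomy for Zariski dense groups (see for instance \cite{Wi15}). We give a direct proof.

\begin{lem}\label{lem:steer}
For every $(\xi,w)\in Y$ there are a directed sequence, with data $(\eta,e)$, and an element $f\in\Gamma$ such that
$$f\xi\neq\eta\quad\text{and}\quad\langle fw,\,h_{f\xi,\eta}(e)\rangle>0.$$
\end{lem}

\begin{proof}
If $k=2$, choose a directed sequence for which $e$ and $w$ have opposite signs, and any $f$ with $f\xi\neq\eta$.

Let $k\geq3$. Fix a directed sequence and a point $\zeta\in\Lambda\setminus\{\eta\}$. Let $Z\subset Y$ be the closure of the orbit of $(\xi,w)$, and let $Z_\zeta$ be its fiber over $\zeta$. The required condition is open, so it suffices to find $w'\in Z_\zeta$ with $\langle w',h_{\zeta\eta}(e)\rangle>0$.

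Let $(\xi',w')\in Z$, and let $\gamma\in\Gamma$ be loxodromic with $\gamma^-\neq\xi'$. In coordinates with $\gamma^-=\infty$ and $\gamma^+=0$, the element $\gamma$ sends $(a,h_{a\infty}z)$ to $(a',h_{a'\infty}mz)$, where $a'=ma/\lambda$. Taking large powers along which $m^n\to1$, we see that
$$(\gamma^+,\ h_{\gamma^+\gamma^-}h_{\gamma^-\xi'}w')\in Z.$$
By the density of fixed pairs, the same holds with $(\gamma^+,\gamma^-)$ replaced by any pair of distinct points of $\Lambda$ whose second entry is not $\xi'$. In particular $Z_\zeta$ is nonempty.

Now take coordinates with $\zeta=\infty$. Since $\Lambda$ spans $\R^{k,1}$, the set $\Lambda_0=\Lambda\setminus\{\infty\}$ affinely spans $\R^{k-1}$. Let $a,b,c\in\Lambda_0$ be distinct. Apply the previous paragraph with the pair $(b,a)$ and then with the pair $(\infty,c)$. By Lemma \ref{lem:reflection}, the set $Z_\zeta$ is invariant under
$$h_{\infty c}h_{cb}h_{ba}h_{a\infty}=r_{b-c}\,r_{a-b}.$$
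Let $\Theta$ be the closed subgroup of $\OO(k-1)$ generated by these maps.

We claim that $\Theta$ acts irreducibly. Let $E$ be an invariant subspace. A nondegenerate triangle with vertices in $\Lambda_0$ has an acute angle. So $\Theta$ contains a rotation of the plane of the triangle, through an angle in $(0,\pi)$, which fixes the orthogonal complement. This plane is therefore parallel to $E$ or to $E^\perp$.

As $k-1\geq2$, every segment joining two points of $\Lambda_0$ is a side of such a triangle, so it is parallel to $E$ or to $E^\perp$. Two segments with a common endpoint are of the same type, since they are collinear or lie in one nondegenerate triangle. Thus all segments are of the same type. Hence $E$ or $E^\perp$ is all of $\R^{k-1}$, which proves the claim.

Since $k-1\geq 2$, the group $\Theta$ fixes no nonzero vector. Each of its orbits in $Z_\zeta$ therefore has barycenter $0$ and spans $\R^{k-1}$. Every nonzero linear form takes a positive value on such an orbit.
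\end{proof}

\subsection{A bounded orbit of null lines}

\begin{proof}[Proof of Proposition \ref{prop:lorentz}]
By Lemma \ref{lem:steer} and compactness, $Y$ is covered by finitely many compact sets $Y_i$, on each of which the conclusion of the lemma holds for a single directed sequence $(\delta_{i,n})$ and a single element $f_i$. Let $H_i^+$ be the limit hyperplane of this sequence, and put $\sigma_{i,n}=\delta_{i,n}f_i$.

Let $Q$ be a compact neighborhood of the identity in the closure of $\varphi(\Gamma)$. The set $\bigcup_{i,n}\varphi(\sigma_{i,n})Q$ is relatively compact. So there is a finite set $F\subset\Gamma$ such that each of its elements is moved into $Q$ by left multiplication by some $\varphi(c)$ with $c\in F$. Let $\mathcal H$ be a compact neighborhood of the finite set of hyperplanes $cH_i^+$.

By \eqref{eq:cocycle} and the definition of a directed sequence, we can now fix $n$ so large that every $\tau=c\,\sigma_{i,n}$, with $c\in F$, satisfies
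\begin{equation}\label{eq:moves}
\tau H\in\mathcal H,\qquad\lambda(\tau,\xi(H))\geq2,\qquad\langle w,d(\tau,H)\rangle\geq1
\end{equation}
whenever $H\in\mathcal H$ and $(\xi(H),w)\in Y_i$. There are finitely many such $\tau$. Let $M$ be a common bound for $|d(\tau,H)|$ on $\mathcal H$.

Start with $\gamma_0=1$ and $D_0=o(H)$, for some $H\in\mathcal H$. Suppose that $\gamma_r$ has been chosen so that $\varphi(\gamma_r)\in Q$ and the line $D_r=\gamma_rD_0$ lies in a hyperplane $H_r\in\mathcal H$. Write $u(D_r)=s_rw$, with $s_r\geq0$ and $|w|=1$. Choose $i$ with $(\xi(H_r),w)\in Y_i$, and then $c\in F$ with $\varphi(c\,\sigma_{i,n}\gamma_r)\in Q$. Put
$$\tau_{r+1}=c\,\sigma_{i,n},\qquad\gamma_{r+1}=\tau_{r+1}\gamma_r.$$
By \eqref{eq:moves} the construction continues indefinitely. By \eqref{eq:position},
$$s_{r+1}\leq s_r+M\quad\text{and}\quad s_{r+1}^2\leq s_r^2-2s_r+M^2.$$
Hence $s_r\leq M^2/2+M$ for all $r$. The lines $D_r$ thus stay in a compact set, and we can choose a bounded sequence of points $y_r\in D_r$.

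The map $\tau_r^{-1}:D_r\to D_{r-1}$ multiplies Euclidean distances by at most $1/2$. Moreover $\|\tau_r^{-1}y_r-y_{r-1}\|\leq C$ for a constant $C$. Summing a geometric series gives
$$\|\gamma_r^{-1}y_r-y_0\|\leq2C.$$
The elements $\gamma_r$ are pairwise distinct, because $\lambda(\gamma_r,\xi(H))$ is strictly increasing. So $(\gamma_r)$ and the points $x_r=\gamma_r^{-1}y_r$ satisfy the conclusion of the proposition, contrary to our assumption.
\end{proof}

\section{Proper actions in signature $(3,2)$}\label{sec:32}

Throughout this section $V=\R^{3,2}$. Two isotropic planes $P,P'$ are {\it transverse} if the bilinear form pairs them perfectly.

\subsection{Exchanging two isotropic planes}
The sign computed in the next lemma is the one behind the nonexistence theorem of Abels, Margulis and Soifer \cite{AMS02} for $\SO(q+1,q)$ with $q$ even. We need a version without Zariski density.

\begin{lem}\label{lem:planes}
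Let $\gamma\in\Isom(V)$. Assume that $1$ is a simple eigenvalue of $L(\gamma)$ and that no other eigenvalue has modulus $1$. Let $P$ be the sum of the generalized eigenspaces for the eigenvalues of modulus less than $1$, which is an isotropic plane. Let $f\in\Isom(V)$ be such that $\det L(f)=1$ and $fP$ is transverse to $P$. Then the group generated by $\gamma$ and $f$ does not act properly.
\end{lem}

\begin{proof}
The space $P^\perp$ is the direct sum of $P$ and the line fixed by $L(\gamma)$. There are a vector $t$ on this line and a point $x$ such that $\gamma x=x+t$.

The plane $P'=f^{-1}P$ is transverse to $P$, so the line $I=(P\oplus P')^\perp$ projects isomorphically onto $P^\perp/P$. Note that $fI\subset P^\perp$. We claim that
\begin{equation}\label{eq:sign}
L(f)v\equiv v\pmod P\qquad\text{for all }v\in I.
\end{equation}
The unipotent radical of the stabilizer of $P$ acts trivially on $P^\perp/P$ and transitively on the isotropic planes transverse to $P$. Choose $b$ in it with $b(fP)=P'$. Then $bL(f)$ exchanges $P$ and $P'$, and so preserves $I$. In dual bases of $P$ and $P'$, its restriction to $P\oplus P'$ has the form
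$$\begin{pmatrix}0&B\\{}^tB^{-1}&0\end{pmatrix}.$$
The blocks have size $2$, so this matrix has determinant $1$. Hence $bL(f)$ is the identity on $I$, which proves \eqref{eq:sign}.

Choose $v\in I$ with $v\equiv t\pmod P$. Since $P^\perp+P'^\perp=V$, there is a point $y\in x+P^\perp$ with $fy\in x+P^\perp$. Put $y_n=y-nv$. Then
\begin{align*}
\gamma^ny_n&=x+L(\gamma)^n(y-x)-nL(\gamma)^n(v-t),\\
\gamma^nfy_n&=x+L(\gamma)^n(fy-x)-nL(\gamma)^n(L(f)v-t).
\end{align*}
The positive powers of $L(\gamma)$ are bounded on $P^\perp$ and decay exponentially on $P$, so both sequences are bounded. The element $\gamma^nf\gamma^{-n}$ maps the first point to the second. These elements are pairwise distinct: otherwise $f$ would commute with a nontrivial power of $\gamma$, and would preserve $P$.
\end{proof}

\subsection{The Zariski closure of the linear part}

\begin{prop}\label{prop:32}
Let $\Gamma\leq\Isom(V)$ be a torsion-free group acting properly. Assume that the Zariski closure $G$ of $L(\Gamma)$ is Zariski connected and nonamenable. Then $G$ preserves a subspace $W$ which is isometric, up to the sign of the form, to $\R^{k,1}$ with $k\in\{2,3\}$. Moreover the restriction of $G$ to $W$ contains $\SO_0(k,1)$.
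\end{prop}

\begin{proof}
Let $S$ be a semisimple Levi factor of $G$. It is noncompact. It has no compact factor, because a compact simple subalgebra of $\mathfrak{so}(3,2)$ is conjugate to $\mathfrak{so}(3)$, whose centralizer is abelian.

Write $V=W\oplus V^S$, where $V^S$ is the space of $S$-fixed vectors and $W$ is the sum of the nontrivial irreducible submodules. The sum is orthogonal, so both summands are nondegenerate. Since $\mathfrak{so}(W)$ is abelian when $\dim W\leq2$, we have $\dim W\geq3$. If $\dim W=5$ then $W$ is irreducible, for otherwise it would have a nondegenerate summand of dimension $2$. The possibilities for $S$, up to local isomorphism, are as follows.
\begin{enumerate}
\item[(a)] $W=V$, and $S$ is $\SO(3,2)$ or an irreducible $\SL(2,\R)$.
\item[(b)] $W$ has signature $(2,2)$, and $S$ is $\SO(2,2)$ or one of its two simple factors.
\item[(c)] $W$ has signature $(3,1)$, $(2,1)$ or $(1,2)$, and $S=\SO(W)$.
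\end{enumerate}

\medskip
\noindent{\it Cases (a) and (b).} In all four groups, $S$ is split, its Weyl group contains $-1$, and the zero weight of $V$ has multiplicity one. The linear part of $[\Gamma,\Gamma]$ is Zariski dense in $[G,G]$, which is the semidirect product of $S$ and a unipotent group. An element of $[G,G]$ has the same eigenvalues as its projection to $S$.

The condition that $1$ be a simple eigenvalue of $s^2$ defines a nonempty Zariski open subset of $S$. By Subsection \ref{sub:discrete}, some element of $[\Gamma,\Gamma]$ satisfies this condition and has real eigenvalues. Its square $\gamma$ satisfies the first hypothesis of Lemma \ref{lem:planes}.

The semisimple part of $L(\gamma)$ has positive eigenvalues and is conjugate in $G$ to an element of a split torus of $S$. It is therefore conjugate in $G$ to its inverse. A conjugating element sends the contracted plane $P$ to the expanded plane, which is transverse to $P$. Transversality is a Zariski open condition, so $fP$ is transverse to $P$ for some $f\in\Gamma$. Since $G$ is Zariski connected, $\det L(f)=1$. Lemma \ref{lem:planes} now contradicts properness, so these cases do not occur.

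\medskip
\noindent{\it Case (c).} If the unipotent radical $U$ of $G$ is trivial, then $S$ is normal in $G$. Hence $G$ preserves $W$, and we are done.

Suppose that $U$ is nontrivial. The nonzero $U$-invariant space $(V^U)^\perp$ contains a nonzero fixed vector. So $J=V^U\cap(V^U)^\perp$ is a nonzero $G$-invariant isotropic subspace. As $W$ is irreducible and $\dim J\leq2$, we have $J\subset V^S$. Therefore $V^S$ has signature $(1,1)$, the space $W$ has signature $(2,1)$, and $J$ is a line.

The group $U$ acts trivially on the irreducible $G$-module $J^\perp/J$. It thus lies in the unipotent radical of the stabilizer of $J$. This radical is isomorphic to $W$ as an $S$-module, so it equals $U$. In particular $S\ltimes U$ is perfect as an algebraic group.

The second derived subgroup $\Gamma''$ acts trivially on the affine line $V/J^\perp$. So for $\gamma\in\Gamma''$, both $\gamma(0)$ and the image of $L(\gamma)-1$ lie in $J^\perp$. The Zariski closure of $L(\Gamma'')$ contains $S\ltimes U$.

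Take a loxodromic $s\in S$ and a nontrivial $b\in U$ commuting with it. On the orthogonal complement of the two isotropic eigenlines of $s$ in $W$, the product $sb$ is a single Jordan block of size $3$. Hence $sb-1$ has rank $4$. By Zariski density, $L(\gamma)-1$ has rank $4$ for some $\gamma\in\Gamma''$. Its image is then all of $J^\perp$ and contains $\gamma(0)$. So $\gamma$ has a fixed point, which is impossible for a nontrivial element of a torsion-free group acting properly.
\end{proof}

\section{The proofs of Theorems \ref{thm:structure} and \ref{thm:main}}\label{sec:proofs}

\noindent{\bf Proof of Theorem \ref{thm:structure}.}
We may change the sign of the form and add summands on which $\Gamma$ acts trivially. It is therefore enough to treat $V=\R^{n,1}$ and $V=\R^{3,2}$. We pass freely to finite index subgroups. By Selberg's lemma, we may assume that $\Gamma$ is torsion-free. We may also assume that $L(\Gamma)$ lies in $\SO_0(V)$ and has a Zariski connected Zariski closure.

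If $L(\Gamma)$ lies in a closed amenable subgroup, then $\Gamma$ is a discrete subgroup of an amenable linear Lie group. It is then virtually solvable, and there is nothing to prove. Assume that this is not the case.

We claim that $L(\Gamma)$ preserves a splitting $V=W\oplus W^\perp$ such that:
\begin{itemize}
\item $W$ is isometric, up to sign, to $\R^{k,1}$ with $k\geq2$;
\item the linear action on $W$ is nonelementary, and its limit set spans $W$;
\item the group $A=\Isom(W^\perp)$ is compact modulo its radical, and hence amenable.
\end{itemize}
For $V=\R^{n,1}$, the group $L(\Gamma)$ is nonelementary. We take for $W$ the span of its limit set, and $W^\perp$ is then definite. For $V=\R^{3,2}$ we apply Proposition \ref{prop:32}, and then $\dim W^\perp\leq2$.

Thus $\Gamma\leq\Isom(W)\times A$. We may assume that its linear part $\overline\Gamma$ on $W$ lies in $\SO_0(k,1)$. Let $\varphi$ be the projection to $A$. The conclusion of Proposition \ref{prop:lorentz} would contradict properness on $V$. Hence $k=2$, and the Margulis invariant of the action on $W$ does not take both signs.

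Next, $\overline\Gamma$ is discrete. The quotient of $\Isom(W)\times A$ by its radical is the product of $\OO(2,1)$ and a compact group. By Auslander's theorem, the closure of $\overline\Gamma$ therefore has a solvable identity component. This component is normalized by a nonelementary group, so it is trivial.

Suppose that $\overline\Gamma$ is cocompact. We may assume that it is a surface group. The kernel $\Gamma_0$ of $\Gamma\to\overline\Gamma$ acts on $W$ by translations. If one of them is nontrivial, then they span $W$, by irreducibility. For a loxodromic $\gamma$, and $\tau\in\Gamma_0$ translating by $v$, we have
$$\alpha(\tau\gamma)=\alpha(\gamma)+\langle v,\nu(\gamma)\rangle,$$
and this would take both signs. So $\Gamma_0$ acts trivially on $W$, and the action on $W$ is given by a cocycle of $\overline\Gamma$. By Theorems \ref{thm:GM} and \ref{thm:thurston}, this cocycle is a coboundary. Then $\Gamma$ fixes a point of $W$ and acts properly on $W^\perp$. So $\Gamma$ embeds discretely in $A$ and is amenable, although it maps onto a surface group. This is a contradiction.

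Hence $\overline\Gamma$ is a finitely generated Fuchsian group which is not cocompact, and so it is virtually free. The kernel $\Gamma_0$ is a discrete subgroup of the amenable linear group $W\times A$, so it is virtually solvable.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm:main}.}
A finite index subgroup of $\pi_1(\Sigma_g)$ is again a surface group. It is not free, and it has no nontrivial virtually solvable normal subgroup. By Theorem \ref{thm:structure}, the conditions $\min(p,q)\geq2$ and $p+q\geq6$ are therefore necessary.

Conversely, assume that they hold, with $p\geq q$. Then either $q=2$ and $p\geq4$, or $p\geq q\geq3$. So $\R^{p,q}$ has an orthogonal summand isometric to $\R^{4,2}$ or to $\R^{3,3}$. Theorem \ref{thm:pairs}, applied to any two distinct points of Teichm\"uller space, gives a proper isometric action of $\pi_1(\Sigma_g)$ on this summand. Extend it trivially to the orthogonal complement. The action is free because the group is torsion-free, and the quotient is the required manifold.
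\qed

\end{document}
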